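# Higher-rank actions preserving a volume and a rigid geometric structure are algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the $C^\infty$ actions of higher-rank semisimple Lie groups and their lattices on closed manifolds that preserve a volume and a rigid geometric structure of algebraic type, such as an affine connection. There is no assumption on dimension, hyperbolicity, ergodicity or analyticity, and the conjugacy with the algebraic model is defined on the whole manifold. This solves a classification problem of Gromov and Zimmer.

## 1. Introduction

Let $G$ be a connected semisimple Lie group with finite centre, all of whose simple factors have real rank at least two. Let $D$ be either $G$ or a lattice in $G$. Replacing $G$ by a finite cover, and $D$ by its preimage, we assume that every finite-dimensional representation of $\mathfrak g$ integrates to $G$. Manifolds, actions and structures are $C^\infty$.

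Zimmer [Z2] and Gromov [Gr] proposed that volume-preserving actions of $D$ with an invariant geometric structure should be classifiable and of algebraic origin. For lattices preserving a volume and a connection, this is Conjecture 1.2 of Fisher's survey [Fi]. We first describe the models.

An *affine $D$-space* is a compact $D$-manifold $Q$ with a framing $\theta:TQ\to\mathfrak l$, where $\mathfrak l$ is a Lie algebra, such that:

- the fields $X_v=\theta^{-1}(v)$ satisfy $[X_v,X_w]=X_{[v,w]}$;
- $d^*\theta=\rho(d)\theta$ for a homomorphism $\rho:G\to\operatorname{Aut}(\mathfrak l)$;
- the volume defined by $\theta$ is ergodic.

Thus $Q$ is a finite union of copies of $\Lambda\backslash L$, where $\Lambda$ is a cocompact lattice in a simply connected Lie group $L$. A diffeomorphism is *affine* if it multiplies the framing by a constant matrix. It is then induced by maps $l\mapsto a\,\alpha(l)$ with $\alpha\in\operatorname{Aut}(L)$.

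Let $S\to\mathcal B$ be a bundle over a closed manifold, with fibre $Q$, whose transition maps are fibrewise affine and commute with $D$. Let a compact Lie group $K$ act freely on $S$, commuting with the fibrewise $D$-action and mapping fibres affinely to fibres. We call the resulting action of $D$ on $S/K$ *standard*.

**Theorem A.** *For an action of $D$ on a closed connected manifold $M$, the following are equivalent.*

1. *It preserves a rigid geometric structure of algebraic type and an absolutely continuous probability measure.*
2. *It is smoothly conjugate to a standard action.*
3. *It preserves an affine connection and a smooth positive density.*

**Corollary B.** *Suppose that (1) holds and that $D$ has a dense orbit. Then $M$ is equivariantly diffeomorphic to $Q/K$, where $Q$ is an affine $D$-space and $K$ is a compact group of affine maps acting freely and commuting with $D$. The geometric structure is locally homogeneous on all of $M$.*

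So in this case a finite-index subgroup acts by a generalized affine action in the sense of [FM]. Without a dense orbit, bundles are needed. For example, $\mathrm{SL}(n,\mathbb Z)$ acts on the torus of $n\times2$ matrices and commutes with $\mathrm{SL}(2,\mathbb Z)$, so every homomorphism $\pi_1(\mathcal B)\to\mathrm{SL}(2,\mathbb Z)$ gives a standard action.

### Previous results

- Connection-preserving actions were classified in low dimensions by Zimmer, Feres [Fe], Goetze [Go] and Zeghib [Ze]; see [Fi]. For lattices in $\mathrm{SL}(n,\mathbb R)$, Zeghib reached dimension $n+1$.
- In arbitrary dimension, global models were known under hyperbolicity. Damjanović, Spatzier, Vinhage and Xu [DSVX] treat accessible, totally partially hyperbolic actions. Lee and Maldonado [LM] classify volume-preserving Anosov actions of lattices in higher-rank simple groups.
- Rodriguez Hertz and Wang [RW] proved that a real-analytic lattice action with an ergodic volume is conjugate, *on an open dense set of full volume*, to the restriction of an affine action. They also announce a nonergodic version on open sets. They need no geometric structure, and the Katok–Lewis examples show that their open set cannot be taken to be $M$. Benveniste and Fisher [BF] showed that those particular examples preserve no rigid structure.
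- By Gromov [Gr], a dense orbit implies local homogeneity on an open dense set. Whether that set is all of $M$ is known in few cases; see Frances [Fr].

What is new is the classification on the whole manifold, in the smooth category and without dynamical hypotheses. The global statement is new even for real-analytic ergodic actions.

### Method

Our use of Killing fields in §§5–6 resembles that of Guillot and Sánchez Godinez [GS] for locally homogeneous connections on surfaces. They identify the local Killing algebra, continue it over the manifold, and use holonomy-invariant objects to obtain a global classification.

Our main tools are cocycle superrigidity and Ratner's drift argument [Ra]. We use Einsiedler's form of that argument [E] and carry it out on a frame bundle. Zimmer [Z3] combined these two tools on homogeneous spaces. Frames with constant structure functions, and displacements in $G$-fixed directions, also appear in [RW].

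Our holonomy-invariant object is a Haar density on a sheaf of Killing fields, normalized by the invariant probability measures. It prevents those measures from escaping as one approaches the degeneracy locus (§6).

## 2. Preliminaries

### Ergodic theory

We use the following known results. For (E1), (E2) and (E4), see [Z1].

**(E1) Borel density.** A measurable equivariant map from an ergodic probability-preserving $D$-space to a real algebraic $G$-variety is almost everywhere constant, with $G$-fixed value. In particular, $D$-invariant subspaces of $G$-modules are $G$-invariant.

**(E2) Moore's theorem.** In an ergodic probability-preserving $G$-action, a unipotent one-parameter subgroup projecting nontrivially to each simple factor is ergodic.

**(E3) Cocycle superrigidity** (Zimmer; Fisher–Margulis [FM, Theorems 1.4, 1.5], applied to the universal cover). Consider a Borel cocycle into a real linear algebraic group $J$ over an ergodic probability-preserving $D$-action, uniformly bounded on compact subsets of $D$. It is cohomologous to $\pi(d)c(d,x)$, where $\pi:G\to J$ is a continuous homomorphism and $c$ takes values in a compact group centralizing $\pi(G)$.

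**(E4) Property (T).** There are a compact set $D_0\subset D$ and a constant $c_0$ such that, for every ergodic invariant probability $\mu$ and every real $f\in L^2(\mu)$,
$$\int f^2d\mu-\Big(\int f\,d\mu\Big)^2\le c_0\sup_{d\in D_0}\int(f\circ d-f)^2d\mu .$$

**(E5) Entropy** (Ruelle, Pesin, Ledrappier–Young; see [LY]). For a smooth diffeomorphism of a closed manifold, the entropy of an invariant probability is at most the integrated sum of its positive exponents. Equality holds for absolutely continuous measures. It holds if and only if the conditional measures on unstable manifolds are absolutely continuous.

For a $G$-module $V$, write $V=V^G\oplus V^+$, where $V^+$ is the sum of the nontrivial irreducible submodules.

We say that a vector field $X$ *preserves* a finite measure $\mu$ if $\int Xf\,d\mu=0$ for all $f\in C_c^\infty$. This condition is linear in $X$, is closed under brackets, and depends only on $X|_{\operatorname{supp}\mu}$. It passes to locally uniform limits of fields and vague limits of probabilities. Differentiating along the flow shows that the local flow of $X$ then preserves $\mu$, and hence its support.

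### Frames and Killing fields

Let $n=\dim M$. Let $\operatorname{pr}:F\to M$ be the bundle of $s$-jets at $0$ of local diffeomorphisms $\mathbb R^n\to M$. Its structure group is the jet group $J$, with Lie algebra $\mathfrak j$. Write $A^*$ for the fundamental field of $A\in\mathfrak j$, and $\hat Y$ for the natural lift of a vector field $Y$ on $M$.

Let $V_0$ be the $J$-module of $(s-1)$-jets of vector fields at $0\in\mathbb R^n$, and let $\lambda:V_0\to\mathbb R^n$ be evaluation at $0$. The canonical form $\theta:TF\to V_0$ is defined by
$$\theta\big(\hat Y(j^s_0f)\big)=j_0^{s-1}(f^*Y).$$
It is invariant under diffeomorphisms of $M$, and $R_h^*\theta=h^{-1}\theta$ for $h\in J$. Its kernel consists of the fundamental vectors of the ideal $\mathfrak n\subset\mathfrak j$ of elements with zero $(s-1)$-jet.

A *geometric structure of algebraic type* is a smooth map $\sigma:F\to Z$ with $\sigma(ph)=h^{-1}\sigma(p)$. Here $Z$ is the set of real points of a smooth variety with an algebraic $J$-action. A structure can be prolonged to any higher order. It is *rigid* if, after prolongation to some order $s\ge2$, the group $\exp\mathfrak n$ acts freely on $\sigma(F)$. Affine connections and pseudo-Riemannian metrics are examples. We fix such an $s$, so that
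$$\ker\theta\cap\ker d\sigma=0.\tag{2.1}$$

Composing $d\sigma$ with a smooth left inverse of $d\sigma|_{\ker\theta}$, we get a form $\eta:TF\to\mathfrak n$ that vanishes on $\ker d\sigma$ and makes $(\theta,\eta)$ a framing. For $v\in V_0$, let $X_v^0$ be the field with $\theta=v$ and $\eta=0$. Any vector with $\theta=v$ and $d\sigma=0$ is a value of $X^0_v$.

A local field $Y$ on $M$ is *Killing* if $d\sigma(\hat Y)=0$. It suffices to check this at one frame over each point.

**Lemma 1.** *A Killing field on a connected open set is determined by one value of its lift. Let $B$ be an open coordinate ball whose closure lies in a chart. A Killing field $Y\neq0$ on $B$ extends smoothly to $\bar B$, and $\theta(\hat Y)$ vanishes nowhere over $\bar B$.*

*Proof.* The equation $\eta(\hat Y)=0$ expresses the derivatives of order $s$ linearly in terms of $j^{s-1}Y$, with coefficients smooth on the whole chart. So $j^{s-1}Y$ solves a linear ordinary differential equation along each segment. Apply uniqueness and Gronwall's inequality. ∎

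**Lemma 2.** *Two local sections $a,b$ of $F$ with $a^*\theta=b^*\theta$ are equal.*

*Proof.* We induct on the order $s$. For $s=1$, $a^*\theta$ is the coframe $a^{-1}$. For $s\ge2$, induction gives $b(x)=a(x)\cdot(\mathrm{id}+P_x)$, with $P_x$ a homogeneous polynomial map of degree $s$. For $u\in T_xM$, we have $a^*\theta(u)-b^*\theta(u)=\partial_{\lambda(a^*\theta(u))}P_x$. All directional derivatives of $P_x$ therefore vanish, and $P_x=0$. ∎

**Lemma 3.** *The stabilizer in $J$ of a nonzero finite measure $\mu$ on $F$ is compact. If $A^*$ preserves $\mu$ and the linear part of $A$ is nilpotent, then $A=0$.*

*Proof.* A compact set carrying more than half of the mass meets its translates under the stabilizer, and $J$ acts properly. This proves compactness. The kernel of $J\to\mathrm{GL}(n,\mathbb R)$ is unipotent, so the Lie algebra of a compact subgroup maps injectively to a space of semisimple matrices. ∎

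## 3. Invariant measures on framed manifolds

In this section $N$ is any $D$-manifold with a framing $\omega:TN\to V$ satisfying $d^*\omega=\rho(d)\omega$, where $\rho$ is a representation of $G$. Let $X_v=\omega^{-1}(v)$, and let $\varphi_v$ be its time-one map. We do not assume completeness. We have
$$d\,\varphi_v(p)=\varphi_{\rho(d)v}(dp),\tag{3.1}$$
and one side is defined exactly when the other is.

**Proposition 4.** *Let $\mu$ be an ergodic invariant probability on $N$, and put $W=\{v:X_v\text{ preserves }\mu\}$. Then $W$ is a $G$-submodule with a $G$-invariant Lie bracket, and $[X_v,X_w]=X_{[v,w]}$ on $\operatorname{supp}\mu$. The orbits of the fields $X_w$, $w\in W$, in $\operatorname{supp}\mu$, which we call leaves, are immersed submanifolds with tangent bundle $\omega^{-1}(W)$. The measure $\mu$ is carried by a finite union $Q$ of leaves, on which it has a positive density that is constant in the framing.*

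*Proof.* **Step 1: leaves.** The subspace $W$ is $D$-invariant, hence $G$-invariant. The structure function $\kappa(v,w)=\omega([X_v,X_w])$ is equivariant. By (E1) it is constant and $G$-fixed on $\operatorname{supp}\mu$. It follows that $\kappa(W,W)\subset W$.

Along the support, the derivative of $\varphi_w$, for $w\in W$, is $\exp(-\kappa(w,\cdot))$ in the framing, so it preserves $W$. The assertion about leaves now follows from the orbit theorem [Sus].

**Step 2: it suffices to find a leaf of positive measure.** By ergodicity, $\mu$ is then carried by the union $Q$ of the finitely many translates of that leaf.

Let $A$ be a relatively compact Lebesgue-null subset of a leaf. For small $w\in W$, we have $\mu(A)=\int1_A(\varphi_wp)\,d\mu(p)$. Averaging over $w$ gives $\mu(A)=0$. So $\mu$ is absolutely continuous on $Q$. Its density in the framing is $D$-invariant because $\det\rho|_W=1$, and is therefore constant.

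**Step 3: reduction to $D=G$.** If $D$ is a lattice, form $(G\times N)/D$ using $(g,p)\sim(gd^{-1},dp)$. Give it the framing $(dg\,g^{-1},\rho(g)\omega)$ and the probability induced by $\mathrm{Haar}\otimes\mu$. The group $G$ acts ergodically, and acts on the framing by $\mathrm{Ad}\oplus\rho$. The space of measure-preserving constant fields is $\mathfrak g\oplus W$, and the leaves are the images of the sets $G\times(\text{leaf})$. A leaf of positive measure there gives one in $N$.

From now on assume that $D=G$ and, for a contradiction, that every leaf is null. Fix an invariant complement $W'$ of $W$.

**Step 4: nearby generic points.** By (E2), there are finitely many ergodic unipotent one-parameter subgroups that generate $G$. By the theorems of Birkhoff and Egorov, there is a compact set $\mathcal G\subset\operatorname{supp}\mu$ of positive measure on which their forward averages converge uniformly to $\int f\,d\mu$, for each $f\in C_c(N)$.

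We claim that there are $p_j,q_j\in\mathcal G$ with
$$q_j=\varphi_{v_j}(p_j),\qquad v_j\in W'\setminus\{0\},\qquad v_j\to0.$$

As $w\to0$ in $W$, we have $\mu\{p\in\mathcal G:\varphi_wp\notin\mathcal G\}=\mu(\varphi_w\mathcal G\setminus\mathcal G)\to0$. Fix a small ball $B_r\subset W$. By Fubini, there is a set $\mathcal G'\subset\mathcal G$ of positive measure whose points $p$ satisfy $\varphi_wp\in\mathcal G$ for more than two thirds of the $w\in B_r$. We take $r$ so small that $(w,v)\mapsto\varphi_v\varphi_wp$ is a chart on the product of the $2r$-balls of $W$ and $W'$, for every $p\in\mathcal G$.

Since leaves are null, there are $p\in\mathcal G'$ and $p_j'\to p$ in $\mathcal G'$, with no $p_j'$ on the leaf of $p$. For $w\in\bar B_r$, write
$$\varphi_w(p'_j)=\varphi_{v_j(w)}\varphi_{h_j(w)}(p).$$
Then $h_j\to\mathrm{id}$ in $C^1$, $v_j\to0$ uniformly, and $v_j$ never vanishes. For large $j$, some $w$ puts both $\varphi_wp'_j$ and $\varphi_{h_j(w)}p$ in $\mathcal G$. This proves the claim.

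**Step 5: drift.** For $f\in C_c^\infty(N)$, let $f_v$ be $f\circ\varphi_v$, extended by zero. There is $\varepsilon(f)>0$ such that, for $|v|\le\varepsilon(f)$, these functions form a smooth family supported in a fixed compact set.

It suffices to find nonzero $y_i\in W'$ tending to $0$ such that, for each $f$,
$$\int f_{y_i}\,d\mu=\int f\,d\mu\quad\text{for all large }i.\tag{3.2}$$
Indeed, Taylor's formula then places any limit of $y_i/|y_i|$ in $W\cap W'$, a contradiction.

If infinitely many $v_j$ are $G$-fixed, then $f(gq_j)=f_{v_j}(gp_j)$ for all $g$. Averaging along one of our subgroups gives (3.2).

Otherwise, pass to a subsequence such that one of our subgroups $u_t$ fixes no $v_j$. Fix $\varepsilon>0$, and let $T_j\to\infty$ be the first positive time with $|\rho(u_{T_j})v_j|=\varepsilon$. The polynomials $P_j(t)=\rho(u_{tT_j})v_j$ have bounded degree and are bounded by $\varepsilon$ on $[0,1]$. A subsequence converges uniformly to a $W'$-valued polynomial $P$ with $|P(1)|=\varepsilon$. By (3.1),
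$$f(u_{tT_j}q_j)=f_{P_j(t)}(u_{tT_j}p_j).$$
Suppose $\varepsilon\le\varepsilon(f)$. Average over $t\in[1-\tau,1]$, let $j\to\infty$, and then let $\tau\to0$. Uniform convergence on $\mathcal G$ gives $\int f\,d\mu=\int f_{P(1)}\,d\mu$. Taking $\varepsilon=1/i$ yields (3.2). ∎

## 4. Frame measures

Assume condition (1) of Theorem A. Given a homomorphism $\pi:G\to J$, define the *twisted action* on $F$ by
$$d*p=(dp)\,\pi(d)^{-1}.$$
It covers the action on $M$. Let $G$ act on $V_0$, $\mathfrak j$, $\mathbb R^n$ and $Z$ through $\pi$, and write $\rho$ for the linear actions. Then
$$(d*)^*\theta=\rho(d)\theta,\qquad\sigma(d*p)=\pi(d)\sigma(p).$$

A *frame measure* is an ergodic probability for the twisted action. The centralizer $C$ of $\pi(G)$ in $J$ acts on frame measures by right translation, written $\mu\mapsto\mu h$.

Let $\mu$ be a frame measure. By (E1), $\sigma$ takes a single, $G$-fixed value $z$ on $\operatorname{supp}\mu$.

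**Lemma 5.** *There are a twisted-invariant open set $N\supset\sigma^{-1}(z)$ and a framing $\omega:TN\to V:=V_0\oplus\mathfrak n$, with first component $\theta$, such that $(d*)^*\omega=\rho(d)\omega$.*

*Proof.* The Zariski closure of $\pi(G)$ is connected and semisimple. By Sumihiro's theorem [Sum], an invariant neighbourhood of $z$ embeds equivariantly in the projective space of a representation. The line representing $z$ is a trivial submodule and has an invariant complement. So an invariant neighbourhood of $z$ embeds equivariantly in a $G$-module.

The map $\mathfrak n\to T_zZ$, $A\mapsto A\cdot z$, is equivariant, and it is injective by (2.1). Composing the embedding with an equivariant linear projection gives an equivariant map $\zeta$ from this neighbourhood to $\mathfrak n$, with $d\zeta(A\cdot z)=A$. Put $\omega=(\theta,d(\zeta\circ\sigma))$, and let $N$ be the set where $\omega$ is defined and invertible. ∎

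Proposition 4 now gives a module $W_\mu$ and a manifold $Q_\mu$. For $w\in W_\mu$, the flow of $X_w$ preserves the support, so $d\sigma(X_w)=0$ there. Hence
$$W_\mu\subset V_0,\qquad X_w=X_w^0\ \text{ on }\operatorname{supp}\mu,$$
and $\theta:TQ_\mu\to W_\mu$ is a framing.

**Lemma 6.** *Let $\Sigma\subset F$ be an immersed submanifold such that $\theta$ maps each tangent space isomorphically onto one subspace $W_1$. If $\mu$ dominates a smooth positive measure on $\Sigma$, then $W_1=W_\mu$ and $\Sigma$ is open in $Q_\mu$.*

*Proof.* Almost every point of $\Sigma$ lies in $Q_\mu$, and $\mu(\Sigma)>0$. So the two manifolds have the same dimension. At a density point of the intersection of $\Sigma$ with a chart of $Q_\mu$, their tangent spaces agree. Thus $W_1=W_\mu$.

Since $\Sigma\subset\operatorname{supp}\mu$, the map $\sigma$ is constant on $\Sigma$, and $T\Sigma=\omega^{-1}(W_\mu)$. Each component of $\Sigma$ is therefore open in a leaf of positive measure. ∎

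In particular, $W_\mu$ and $Q_\mu$ do not depend on $\zeta$, and $Q_{\mu h}=Q_\mu h$ for $h\in C$.

**Lemma 7.** *For $q\in Q_\mu$, let $\mathfrak k=\{A\in\mathfrak j:A^*(q)\in T_qQ_\mu\}$. Then $\mathfrak k$ lies in the Lie algebra of a compact group and is fixed pointwise by $G$. The map $\lambda$ is injective on $W_\mu^+$.*

*Proof.* By (2.1), $\mathfrak k$ consists of the $A$ such that $A\cdot z=0$ and the image $\bar A$ of $A$ in $V_0$ lies in $W_\mu$. It is thus a $G$-module, isomorphic to $W_\mu\cap\ker\lambda$.

For such $A$, we have $A^*=X_{\bar A}$ on the support, so $A^*$ preserves $\mu$ and Lemma 3 applies. A nontrivial submodule of $\mathfrak k$ would contain a vector of nonzero weight for a maximal split torus. The linear part of such a vector is nilpotent, which Lemma 3 excludes. ∎

Call $\mu$ *full* if $\dim W_\mu^+=\dim(\mathbb R^n)^+$. By Lemma 7, this is equivalent to $\lambda(W_\mu)\supset(\mathbb R^n)^+$.

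**Proposition 8.** *For some $\pi$, there is a full frame measure.*

*Proof.* Choose an $\mathbb R$-regular element $\gamma\in D$; for lattices see [PR]. In every nontrivial $G$-module it has an eigenvalue of modulus greater than one.

The absolutely continuous invariant measure satisfies the entropy equality for $\gamma$. Both sides of that equality integrate over the $D$-ergodic decomposition. By (E5), some $D$-ergodic component $\nu$ has absolutely continuous conditionals on the unstable manifolds of $\gamma$.

Apply (E3) to $\nu$, using a Borel section of $F$ with relatively compact image. We obtain $\pi$ and a measurable section $\tau$ with
$$d\tau(x)=\tau(dx)\pi(d)c(d,x),$$
where $c$ takes values in a compact subgroup $K_0\subset C$. The image of $\nu\otimes\mathrm{Haar}$ under $(x,k)\mapsto\tau(x)k$ is twisted-invariant. Let $\mu$ be an ergodic component that projects to $\nu$.

Regard frames as linear maps $\mathbb R^n\to TM$. Then $d\gamma^j\circ q=(\gamma^j*q)\circ\rho(\gamma)^j$. By recurrence, for $\mu$-almost every $q$, the unstable space at $\operatorname{pr}q$ is $qE^u$, where $E^u\subset\mathbb R^n$ is the expanding subspace of $\rho(\gamma)$.

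The map $\operatorname{pr}|_{Q_\mu}$ has constant rank. So $Q_\mu$ is covered by countably many open sets that project onto embedded submanifolds $M_i$, with tangent spaces $q\lambda(W_\mu)$. By absolute continuity, $\nu$-almost every $x\in M_i$ is a density point of the intersection of $M_i$ with its unstable manifold. At such a point the unstable space lies in $T_xM_i$. Hence $E^u\subset\lambda(W_\mu)$. By the choice of $\gamma$, the module $\mathbb R^n/\lambda(W_\mu)$ is trivial. ∎

## 5. The Killing sheaf

Fix this $\pi$, and put
$$P=\bigcup_{\mu\text{ full}}Q_\mu,\qquad U=\operatorname{pr}(P)\ne\emptyset .$$
The set $P$ is $C$-invariant. For $\xi\in\mathfrak g$, write $\xi^*=(d\pi(\xi))^*$.

For $\mu$ full and $q\in Q_\mu$, define
$$\mathfrak a(\mu,q)=\{(Y,\xi):\ Y\text{ a Killing germ at }\operatorname{pr}q,\ \ \xi\in\mathfrak g,\ \ \hat Y(q)-\xi^*(q)\in T_qQ_\mu\}.$$
Let $\mathfrak s(\mu,q)$ be the subspace where $\xi=0$.

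**Proposition 9.** *The projection $\mathfrak a(\mu,q)\to\mathfrak g$ is onto, and $Y\mapsto\hat Y(q)$ is an isomorphism $\mathfrak s(\mu,q)\to T_qQ_\mu$. Let $\delta(\mu,q)$ be the density on $\mathfrak s(\mu,q)$ corresponding to that of $\mu$.*

*The set $U$ is open, and $P\to U$ has smooth local sections. The triple $(\mathfrak a,\mathfrak s,\delta)$ depends only on $\operatorname{pr}q$, and is locally constant on $U$.*

*Proof.* **Step 1: a tube.** Write $Q=Q_\mu$ and $W=W_\mu$, and use the framing of Lemma 5. Let $E$ be a complement of $W^G$ in $V^G$. Choose a small ball $Q_0\ni q$ in $Q$ and a small ball $E_0\ni0$ in $E$. By (3.1), the map
$$\Psi(q',v)=\varphi_v(q')$$
is defined and equivariant on $T=(D*Q_0)\times E_0$. The set $D*Q_0$ is open and conull in $Q$. Since $\mu$ is full, $\Phi=\operatorname{pr}\circ\Psi$ is a submersion at $(q,0)$. After shrinking $Q_0$ and $E_0$, it is a submersion on $T$.

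Apply (E1) for each fixed $v$. We get
$$\Psi^*\theta=a_v\circ\theta|_Q+b_v\,dv,\qquad\sigma\circ\Psi=z_v,\tag{5.1}$$
where $a_v:W\to V_0$ is $G$-equivariant, $b_v$ takes values in $V_0^G$, and $z_v$ is $G$-fixed. By (2.1), $a_v$ is injective.

The measure $\mu_v=(\varphi_v)_*\mu$ is a frame measure. By Lemma 6, $\varphi_v(D*Q_0)$ is open in $Q_{\mu_v}$, and $W_{\mu_v}=a_vW\cong W$. Thus $\mu_v$ is full and $\Psi(T)\subset P$. This proves that $U$ is open and gives the local sections.

**Step 2: Killing fields.** The framing identifies $Q_0$ with an open subset of a Lie group with Lie algebra $W$, and $\mathfrak g$ acts on $W$ by derivations. So for each $\xi\in\mathfrak g$ there are fields $R$ on $Q_0$ with
$$\mathcal L_R\theta=d\rho(\xi)\,\theta .$$
For $\xi=0$ these are the right-invariant fields. They frame $Q_0$ and commute with the $X_w$.

Let $\psi_t$ be the local flow of $(R,0)$ on $Q_0\times E_0$. By (5.1), the maps $\Psi$ and $(\Psi\circ\psi_t)\,\pi(\exp t\xi)$ pull $\theta$ back to the same form. In particular, $\psi_t$ preserves $\ker d\Phi=\ker(\lambda\Psi^*\theta)$.

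Take a connected neighbourhood $T_0\subset Q_0\times E_0$ of $(q,0)$ on which $\Phi$ has connected fibres. Then $(R,0)$ projects to a field $Y$ on $\Omega=\Phi(T_0)$. By Lemma 2, applied along local sections of $\Phi$, the lifted flow of $Y$ carries $\Psi$ to $(\Psi\circ\psi_t)\,\pi(\exp t\xi)$. Differentiating gives
$$\hat Y\circ\Psi=d\Psi(R,0)+\xi^*\circ\Psi.$$
By (5.1), $Y$ is Killing.

For every $(q',v)\in T_0$, the pairs $(Y,\xi)$ so obtained form a subspace of $\mathfrak a(\mu_v,\Psi(q',v))$ of dimension $\dim W+\dim\mathfrak g$. By Lemma 1, this is the whole space. This proves the first assertion.

The flows of the $X_w$ preserve both $\mu$ and the right-invariant fields. Hence the density of $\mu$ is constant on a basis of right-invariant fields. Since $\mu_v=(\varphi_v)_*\mu$, the triples attached to all the pairs $(\mu_v,\Psi(q',v))$, for $(q',v)\in T_0$, are germs of a single triple on $\Omega$.

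**Step 3: independence of choices.** Let $(\mu',q')$ be a second pair over the same point $x$, and denote its tube by primes. The images of $\mu\otimes dv$ and $\mu'\otimes dv'$ in $M$ are invariant and absolutely continuous. Let $\bar\nu$ be their minimum. Integrating the products of the conditional measures over $\bar\nu$ gives a finite invariant measure on $T\times_MT'$.

On this space define $h\in J$ by $\Psi'=\Psi h$. It is equivariant for conjugation by $\pi$. On almost every ergodic component, $v$ and $v'$ are constant, and the marginals are $\mu$ and $\mu'$. By (E1), $h$ is also constant and lies in $C$. Thus $\mu'_{v'}=\mu_vh$ almost everywhere.

Right translation by $C$ preserves every $\hat Y$ and every $\xi^*$, so it does not change the triple. The part of $T_0\times_MT_0'$ over any neighbourhood of $x$ has positive measure, since $\Phi$ and $\Phi'$ are submersions. So the two triples have equal germs at points arbitrarily close to $x$. By Lemma 1, they agree near $x$. ∎

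## 6. The Killing sheaf has no boundary

**Proposition 10.** $U=M$.

*Proof.* Otherwise there are an open coordinate ball $B\subset U$, with closure in a chart, and a point $x\in\partial B\setminus U$. The triple $(\mathfrak a,\mathfrak s,\delta)$ is constant on $B$. By Lemma 1, its fields extend smoothly to $\bar B$.

Choose $x_j\to x$ in $B$, full measures $\mu_j$, and frames $q_j\in Q_{\mu_j}$ over $x_j$.

**Step 1: mass survives in the limit.** Let $h_j\in J$ be any elements such that $p_j=q_jh_j$ converges to a frame $p$ over $x$. After extraction, $\mu_jh_j$ converges vaguely to a measure $\mu_\infty$ of mass at most one, supported in $\{\sigma=\sigma(p)\}$.

The linear maps $w_j:\mathfrak s\to V_0$ given by $w_j(Y)=\theta(\hat Y(p_j))$ converge to $w(Y)=\theta(\hat Y(p))$. By Lemma 1, $w$ is injective.

The manifold $Q_{\mu_j}h_j$ lies in a level set of $\sigma$, and $\theta$ frames it with values in $w_j(\mathfrak s)$. The fields $X^0_{w_j(Y)}$ agree on $\operatorname{supp}(\mu_jh_j)$ with the right translates of the fields $X_u$, $u\in W_{\mu_j}$. They therefore preserve $\mu_jh_j$, and their local flows preserve $Q_{\mu_j}h_j$. Passing to the limit,
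$$X^0_{w(Y)}\text{ preserves }\mu_\infty\quad\text{for every }Y\in\mathfrak s.\tag{6.1}$$

Let $e_j(Y)$ be the image of $p_j$ under the time-one map of $X^0_{w_j(Y)}$. On a fixed small ball of $\mathfrak s$, the maps $e_j$ converge smoothly to an embedding $e$ with $e(0)=p$. For large $j$ they are open embeddings into $Q_{\mu_j}h_j$.

The density of $\mu_jh_j$ is constant in the framing. At $p_j$ it corresponds to $\delta$, *which does not depend on $j$*. Its pullback by $e_j$ is therefore
$$|\det(w_j^{-1}\circ\theta\circ de_j)|\,\delta.$$
These densities converge to a smooth positive density on a small ball. Let $\Sigma\ni p$ be the image of that ball under $e$. We conclude that
$$\mu_\infty\text{ dominates a smooth positive measure on }\Sigma,\quad\text{and }\theta:T\Sigma\to w(\mathfrak s)\text{ is a framing}.\tag{6.2}$$
In particular, $\mu_\infty\neq0$.

**Step 2: no nonzero $Y\in\mathfrak s$ vanishes at $x$ with nilpotent linear part.** For such a field, $\hat Y(p)=A^*(p)$, where $A\ne0$ has nilpotent linear part and $A\cdot\sigma(p)=0$. Hence $A^*=X^0_{w(Y)}$ on $\{\sigma=\sigma(p)\}$. By (6.1), $A^*$ preserves $\mu_\infty$. This contradicts Lemma 3.

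**Step 3: the $h_j$ can be chosen in $C$.** Fix $\xi\in\mathfrak g$. By Proposition 9, there is a unique $Y_j$ with $(Y_j,\xi)\in\mathfrak a$ and $\hat Y_j(q_j)=\xi^*(q_j)$. This field vanishes at $x_j$, and its linear part there is conjugate to the fixed matrix $d\rho(\xi)$. Also $Y_j-Y_1\in\mathfrak s$.

If $(Y_j)$ were unbounded, a subsequence of $Y_j/\|Y_j\|$ would converge to a nonzero $Y\in\mathfrak s$. This field would vanish at $x$, and all eigenvalues of its linear part would be zero. Step 2 excludes this.

So, after extraction, $Y_j$ converges for each $\xi$. Since $\hat Y_j(p_j)=(\operatorname{Ad}(h_j^{-1})d\pi(\xi))^*(p_j)$, the homomorphisms $\operatorname{Ad}(h_j^{-1})\circ d\pi$ converge.

By Whitehead's lemma, the $J$-orbits in the space of Lie algebra homomorphisms $\mathfrak g\to\mathfrak j$ are open [NR], and hence closed. Thus $h_j^{-1}C$ converges in $J/C$. Write $h_j=c_jb_j$, with $c_j\in C$ and $b_j$ convergent. Then $q_jc_j$ converges, and we may repeat Step 1 with $h_j=c_j$.

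**Step 4: the limit is a full frame measure.** Now each $\mu_jh_j$ is a full frame measure, so $\mu_\infty$ is twisted-invariant. We argue as in Glasner–Weiss [GW]. The inequality (E4) passes to the limit for $f\in C_c(F)$, and then holds on $L^2(\mu_\infty)$ by density. For an invariant set $A$, it gives $\mu_\infty(A)\le\mu_\infty(A)^2$. Since $\mu_\infty$ is nonzero and has mass at most one, it is an ergodic probability.

By (6.2) and Lemma 6, we have $p\in Q_{\mu_\infty}$ and $W_{\mu_\infty}=\lim W_{\mu_jh_j}$. The dimensions of the trivial and nontrivial parts of a submodule are preserved under limits, so $\mu_\infty$ is full. Hence $x\in U$, a contradiction. ∎

## 7. Proofs of the main results

### Theorem A, (1) ⇒ (2)

**The set $P$ is a principal $C$-bundle over $M$.** Suppose that $q\in Q_\mu$ and $qh$ both lie in $P$. For $\xi\in\mathfrak g$, choose $(Y,\xi)\in\mathfrak a$ with $\hat Y(qh)=\xi^*(qh)$. Evaluating at $q$ and using Proposition 9 gives
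$$\chi(\xi):=\operatorname{Ad}(h)d\pi(\xi)-d\pi(\xi)\in\mathfrak k.$$
By Lemma 7, $\mathfrak k$ commutes with $d\pi(\mathfrak g)$, so $\chi$ is a homomorphism into the Lie algebra of a compact group. Since $\mathfrak g$ has no compact factor, $\chi=0$ and $h\in C$. Together with the local sections and Proposition 10, this proves the claim.

**Each $Q_\mu$ with $\mu$ full is compact.** The lifts of $\mathfrak s$ span a smooth $C$-invariant distribution on $P$. The $Q_\mu$ are integral manifolds covering $P$, so the distribution defines a foliation. The density $\delta$ gives a smooth $C$-invariant density on its leaves, which restricts to $\mu$ on $Q_\mu$.

If $Q_\mu$ and $Q_{\mu'}$ meet, they share an open subset of a leaf, and ergodicity gives $\mu=\mu'$. Since leaves are connected, each $Q_\mu$ is a finite union of entire leaves.

Choose a $C$-invariant Riemannian metric on $P$. Because $P/C=M$ is compact, the leaves are complete, and their unit balls have $\delta$-volume bounded below. A leaf of finite volume therefore has finite diameter and is compact. By Proposition 4, $Q_\mu$ is an affine $D$-space.

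**The $Q_\mu$ are the fibres of a bundle.** Since $Q_\mu$ is compact, the tube map $\Psi$ of §5 is defined on all of $Q_\mu\times E_0$ for small $E_0$. We have $V\cong\mathbb R^n\oplus\mathfrak j$ as $G$-modules, so
$$\dim Q_\mu+\dim E=\dim W_\mu^++\dim V^G=n+\dim C=\dim P.$$
The map $\Psi$ is an immersion along $Q_\mu\times\{0\}$ and embeds that set. After shrinking $E_0$, it is an equivariant diffeomorphism onto an open subset of $P$.

The set $\varphi_v(Q_\mu)$ is compact, open and conull in $Q_{\mu_v}$, so it equals $Q_{\mu_v}$. By (5.1), $\varphi_v$ is affine on $Q_\mu$.

These charts make the set $\mathcal B'$ of full measures a manifold. It is Hausdorff because disjoint compact fibres have disjoint tubes. The map $P\to\mathcal B'$ is a bundle whose transition maps are fibrewise affine and commute with $D$. The group $C$ maps fibres affinely to fibres. The isomorphism type of the fibre is locally constant and $C$-invariant, hence constant, since $M$ is connected.

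**Reduction to a compact group.** The action of $C$ on $\mathcal B'$ is proper, because it is proper on $P$ and $P\to\mathcal B'$ is a proper map. The algebraic group $C$ has finitely many components. Abels' theorem [Ab] then gives a smooth $C$-equivariant map $\mathcal B'\to C/K$, where $K$ is a maximal compact subgroup.

Let $\mathcal B\subset\mathcal B'$ and $S\subset P$ be the preimages of the base point. Then $S\to M$ is a principal $K$-bundle invariant under the twisted action, and $S\to\mathcal B$ is a bundle of the required kind. So $M=S/K$ is standard. ∎

### Theorem A, (2) ⇒ (3) ⇒ (1)

In a local trivialization of $S\to\mathcal B$, identify $TS$ with $T\mathcal B\oplus\mathfrak l$, on which $D$ acts by $1\oplus\rho$. Apply (E1) on each fibre. The changes of these identifications, and the derivatives of the elements of $K$, are constant along fibres and commute with $G$.

Thus $TS$ is the pullback of a $K$-equivariant bundle $\mathcal T$ of $G$-modules over $\mathcal B$, and $D$ acts through $G$. For the same reason, the directions of the $K$-orbits come from a subbundle of $\mathcal T$ on which $G$ acts trivially.

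Using partitions of unity and averaging over $K$, choose a $G\times K$-invariant complement $\mathcal T'$ to this subbundle. Choose also a $K$-invariant density on $\mathcal T'$, and a $K$-invariant connection on $\mathcal T'$ commuting with $G$. The density is $G$-invariant because $G$ has no nontrivial characters.

The pullback of $\mathcal T'$ is a $D\times K$-invariant horizontal distribution for $S\to M$, with an invariant density and an invariant connection. Applying these to horizontal lifts gives a $D$-invariant density and affine connection on $M$. This proves (3). Since affine connections are rigid structures of algebraic type, (3) implies (1). ∎

### Corollary B

The continuous map $M\to\mathcal B/K$ is $D$-invariant and has Hausdorff target. If $D$ has a dense orbit, this map is constant, so $K$ is transitive on $\mathcal B$. Hence $M$ is the quotient of one fibre $Q_\mu$ by its stabilizer in $K$. In particular, $Q_\mu\to M$ is a surjective submersion. By Proposition 9, the Killing fields in $\mathfrak s$ span every tangent space of $M$, so $\sigma$ is locally homogeneous everywhere. ∎
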